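\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pf}{\mathrm{Pf}}
\begin{document}
\title[Tverberg points in two-dimensional spaces]
{Maps from the $(3r-1)$-simplex to a two-dimensional space identify points of $r$ disjoint faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Volovikov and Karasev says that if $r$ is a prime power, then every continuous map from
a simplex with $(d+1)r$ vertices to a $d$-dimensional metric space identifies points of $r$ pairwise
disjoint faces. The equivariant methods behind this theorem are not available for other values of $r$,
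and for those values the topological Tverberg conjecture is known to fail in high dimensions. We prove
that for $d=2$ the theorem holds for every $r$. The number $3r$ cannot be lowered. The main step is a
formula of Tutte--Berge type for the largest number of disjoint triangles in the support of a rational
$2$-cocycle.

{\it 2020} MSC: 52A35, 55M20, 55M10, 05C70, 05B35
\end{abstract}
\maketitle

\section{Introduction}
For a finite set $X$, let $\Delta_X$ be the simplex with vertex set $X$. We identify its faces with
the nonempty subsets of $X$.

\begin{definition}
An \emph{$r$-fold Tverberg point} of a map $f:\Delta_X\rightarrow Y$ is a point of
$f(\sigma_1)\cap\dots\cap f(\sigma_r)$, where $\sigma_1,\dots,\sigma_r$ are pairwise disjoint faces.
\end{definition}

Tverberg \cite{tv}, extending work of Birch \cite{bi} in the plane, proved that an affine map
$\Delta_X\rightarrow\R^d$ has an $r$-fold Tverberg point when $|X|\geq(d+1)(r-1)+1$. The same is true
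of continuous maps if $r$ is a prime, by B\'ar\'any, Shlosman and Sz\H{u}cs \cite{bss}, or a prime
power, by \"Ozaydin \cite{oz} and Volovikov \cite{vo1}. For every other $r\geq2$ it is false once $d$
is large, as was shown by Frick \cite{fr} (see also \cite{bfz}) using the work of \"Ozaydin and of
Mabillard and Wagner \cite{mw}.

When $\R^d$ is replaced by an arbitrary metric space of covering dimension $d$, more vertices are
needed. For a prime power $r$ the exact number is $(d+1)r$. This is due to Izydorek and Jaworowski
\cite{ij} for $r=2$, and to Volovikov \cite{vo2} and Karasev \cite{ka} in general. Karasev's lower
bound is valid for all $r$, which leaves the question of whether $(d+1)r$ vertices are enough when $r$
is not a prime power. For Euclidean targets the corresponding question is discussed in
\cite{bfz,bs,fs}. For general targets, the bound supplied by these theorems is $(d+1)q$, where $q$ is
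the least prime power with $q\geq r$. Our main theorem answers the question in dimension two.

\begin{theorem}\label{thm:main}
Let $r$ be any positive integer, let $|X|\geq 3r$, and let $Y$ be a metric space of covering dimension
at most two. Then every continuous map $f:\Delta_X\rightarrow Y$ has an $r$-fold Tverberg point.
\end{theorem}

The first new case is $r=6$, where the number of vertices drops from $21$ to the optimal value $18$.
We do not treat targets of dimension three or more, nor the sharper bound $3r-2$ conjectured for the
particular target $\R^2$ (see \cite{sz}).

The proof takes place at the level of rational chains, and for this reason it also applies to abstract
convexity. A finite simplicial complex is \emph{$2$-Leray over $\Q$} if $H_i(L;\Q)=0$ for every induced
subcomplex $L$ and every $i\geq2$.

\begin{theorem}\label{thm:leray}
Let $|X|\geq3r$. Suppose that a nonempty set $A_\sigma$ is given for each face $\sigma$ of $\Delta_X$,
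with $A_\sigma\subseteq A_\tau$ whenever $\sigma\subseteq\tau$. If the nerve of the indexed family
$(A_\sigma)$ is $2$-Leray over $\Q$, then there are pairwise disjoint faces $\sigma_1,\dots,\sigma_r$
with $A_{\sigma_1}\cap\dots\cap A_{\sigma_r}\neq\emptyset$.
\end{theorem}

No group action is used. Near each point of the target, the local degrees of the triangles of
$\Delta_X$ form $2$-cocycles. Theorem \ref{thm:minmax} shows that if such a cocycle is not supported on
$r$ disjoint triangles, then it is trivial on a large complete multipartite graph. Any three of these
graphs overlap enough to allow the construction of a chain map from the target back to the simplex,
and this chain map violates the Hopf trace formula.

Several of the ideas come from elsewhere. Sch\"oneborn and Ziegler \cite{sz} restated the Euclidean
problem in terms of winding numbers, of which our cocycles are the analogue. Chain maps are used in
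place of continuous maps in \cite{gpptw}. The use of Pfaffians with indeterminate entries goes back to
Tutte \cite{tu}, and the partition problem in Section \ref{sec:pf} is of the kind studied for linear
delta-matroids in \cite{gim}. Section \ref{sec:flat} follows the pattern of the proof of the
Tutte--Berge formula through Gallai's lemma (see \cite[Chapter 3]{lp}).

\section{Preliminaries}\label{sec:pre}
All chains, cochains and homology groups are simplicial and have rational coefficients. Faces with two
and three vertices are called edges and triangles. Since $\Delta_X$ is acyclic, each $2$-cocycle $w$ on
it has the form $\delta c$, that is,
\[ w(x,y,z)=c_{xy}-c_{xz}+c_{yz} \]
for a skew-symmetric matrix $c$. This matrix is unique up to replacing $c_{xy}$ by $c_{xy}+s_y-s_x$.
The \emph{support} of $w$ is the set of triangles on which $w$ is nonzero.

\begin{definition}
Let $K$ be a finite simplicial complex, and let $F:C_*(\Delta_X)\rightarrow C_*(K)$ be a chain map.
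A face $\sigma$ of $\Delta_X$ \emph{covers} a vertex $y$ of $K$ if, for some face
$\rho\subseteq\sigma$, a simplex containing $y$ has nonzero coefficient in $F(\rho)$.
\end{definition}

We will deduce both theorems of the introduction from the following statement.

\begin{theorem}\label{thm:chain}
Let $|X|\geq3r$, let $K$ be a finite simplicial complex of dimension at most two, and let
$F:C_*(\Delta_X)\rightarrow C_*(K)$ be a chain map that preserves the augmentation. Then some vertex of
$K$ is covered by $r$ pairwise disjoint triangles.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:chain}]
Suppose that $f$ has no $r$-fold Tverberg point. The sets $f(\sigma)$ are compact, so each point of
$f(\Delta_X)$ has an open neighborhood that meets only those $f(\sigma)$ which contain the point. The
compact space $f(\Delta_X)$ has dimension at most two. We may therefore refine these neighborhoods to a
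finite open cover of it in which no point lies in more than three members. Taking preimages gives an
open cover $\mathcal U$ of $\Delta_X$ whose nerve $K$ has dimension at most two, and no member of which
meets $r$ pairwise disjoint faces.

Subdivide $\Delta_X$ so finely that the closed star of each vertex $v$ of the subdivision lies in a
member $U(v)$ of $\mathcal U$. Then $v\mapsto U(v)$ is a simplicial map to $K$. Let $F$ be the
subdivision operator followed by the induced chain map. If a face $\sigma$ covers the vertex $U$ of
$K$, then $U=U(v)$ for some point $v$ of $\sigma$, and so $U$ meets $\sigma$. This contradicts Theorem
\ref{thm:chain}.
\end{proof}

For Theorem \ref{thm:leray} we first build a two-dimensional target, by a construction of Bestvina
\cite{be}.

\begin{proof}[Proof of Theorem \ref{thm:leray} from Theorem \ref{thm:chain}]
Let $N$ be the nerve. In a $2$-Leray complex the link of every face has no homology in degrees two and
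higher (see \cite{km}). We define an acyclic complex $K_P$ of dimension at most two for each nonempty
face $P$ of $N$, by descending induction. It will be obtained from
\[ K_{>P}=\bigcup_{Q\supsetneq P}K_Q \]
by adding a new vertex $y_P$ and some simplices that contain $y_P$. Thus a simplex added at the face
$Q$ belongs to $K_P$ exactly when $P\subseteq Q$. It follows that $K_P\cap K_{P'}=K_{P\cup P'}$ if
$P\cup P'$ is a face of $N$, and that the intersection is empty otherwise.

The complex $K_{>P}$ is the union of the acyclic subcomplexes $K_{P\cup\{v\}}$, where $v$ runs over the
vertices of the link of $P$. Their nonempty intersections are acyclic, and their nerve is that link. By
the homological nerve theorem, $H_2(K_{>P})=0$. Join $y_P$ by an edge to each vertex of $K_{>P}$. The
resulting complex is connected, and its first homology is spanned by the boundaries of the triangles
formed by $y_P$ and an edge of $K_{>P}$. Add a set of these triangles whose boundaries form a basis of
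that homology group. This gives the acyclic complex $K_P$. Let $K$ be the union of all the $K_P$.

For a face $\sigma$ of $\Delta_X$, the set $P(\sigma)=\{\tau:\tau\supseteq\sigma\}$ is a face of $N$,
and $K_{P(\sigma)}$ increases with $\sigma$. The acyclic carrier theorem gives an augmentation
preserving chain map $F$ with $F(\sigma)\in C_*(K_{P(\sigma)})$. By Theorem \ref{thm:chain}, there are
pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ such that the complexes $K_{P(\sigma_i)}$ have a
common vertex. Hence the union of the $P(\sigma_i)$ is a face of $N$, and it contains
$\sigma_1,\dots,\sigma_r$.
\end{proof}

\section{A sufficient condition for Tverberg points}\label{sec:suf}
In this section we reduce Theorem \ref{thm:chain} to a statement about a single cocycle.

\begin{definition}\label{def:bar}
A \emph{$k$-barrier} on $X$ consists of a subset $S\subseteq X$ and a partition of $X\setminus S$ into
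\emph{classes} $C_1,\dots,C_m$ of odd size, such that
\begin{equation}\label{eq:bar}
|S|+\sum_{i=1}^m\frac{|C_i|-1}{2}\leq k.
\end{equation}
Its \emph{graph} $J$ has vertex set $X\setminus S$, two vertices being adjacent when they lie in
different classes. The barrier is \emph{flat} for the $2$-cocycle $w=\delta c$ if $c$ vanishes on every
$1$-cycle of $J$.
\end{definition}

We usually denote a barrier by its graph. Flatness does not depend on the choice of $c$, and for a
fixed barrier it is a linear condition on $w$. It holds if and only if $c$ can be chosen to vanish on
all edges of $J$.

\begin{remark}\label{rem:three}
Inequality \eqref{eq:bar} says that $m\geq|X|-2k+|S|$. If $|X|\geq3k+3$, there are therefore at least
three classes. Then $J$ is connected, every vertex of $J$ lies on an edge of $J$, and every edge of $J$
lies in a triangle of $J$.
\end{remark}

\begin{lemma}\label{lem:two}
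Let $|X|\geq3k+3$, and let $J$ and $J'$ be $k$-barriers with vertex sets $X\setminus S$ and
$X\setminus S'$. There is a set $M(J,J')\subseteq X\setminus(S\cup S')$ that induces a connected
subgraph of $J\cap J'$ and whose complement in $X$ either equals $S\cup S'$ or has fewer than $k$
elements.
\end{lemma}

\begin{proof}
Put $n=|X|$ and $W=X\setminus(S\cup S')$, a nonempty set. If $J\cap J'$ is connected we take
$M(J,J')=W$. Otherwise write $W=W_0\sqcup W_1$, with both parts nonempty and no edge of $J\cap J'$
between them. We claim that
\begin{equation}\label{eq:cover}
W\subseteq C\cup C'\quad\text{for some class $C$ of $J$ and some class $C'$ of $J'$.}
\end{equation}

If $J\cap J'$ has no edges, take the two classes containing any one element of $W$. Suppose instead
that it has an edge, say in $W_0$, whose ends lie in $C_1\cap C_1'$ and $C_2\cap C_2'$. Here
$C_1\neq C_2$ are classes of $J$ and $C_1'\neq C_2'$ are classes of $J'$. An element of $W_1$ shares a
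class with each end, so it lies in $C_1\cap C_2'$ or in $C_2\cap C_1'$. If $W_1$ meets only one of these
two sets, then \eqref{eq:cover} holds, because every element of $W_0$ shares a class with every element
of $W_1$. If $W_1$ meets both, then for the same reason
$W_0\subseteq(C_1\cap C_1')\cup(C_2\cap C_2')$. In that case $W$ lies in both $C_1\cup C_2$ and
$C_1'\cup C_2'$, and \eqref{eq:bar} gives
\[ n\leq 2k+2-|S|+|S'|\quad\text{and}\quad n\leq2k+2-|S'|+|S|. \]
Adding these gives $n\leq2k+2$, which is false. This proves \eqref{eq:cover}.

Let $B=W\setminus C$ and $B'=W\setminus C'$. Then $B\subseteq C'$ and $B'\subseteq C$, so these sets
are disjoint, and every element of $B$ is adjacent to every element of $B'$ in both graphs. Since
$|C|\leq2(k-|S|)+1$, and similarly for $C'$, we have
\[ |B|\geq n-2k-1+|S|-|S'|,\qquad |B'|\geq n-2k-1+|S'|-|S|. \]
Both bounds are positive. Thus $M(J,J')=B\cup B'$ induces a connected subgraph, and its complement has
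at most $4k+2-n<k$ elements.
\end{proof}

We fix one such set $M(J,J')=M(J',J)$ for each pair of barriers.

\begin{corollary}\label{cor:three}
Let $|X|\geq3k+3$, and let $J_0$, $J_1$, $J_2$ be $k$-barriers. Then $M(J_0,J_1)$, $M(J_1,J_2)$ and
$M(J_2,J_0)$ have a common element.
\end{corollary}

\begin{proof}
Let $X\setminus S_i$ be the vertex set of $J_i$, and let $E_{ij}$ be the complement of $M(J_i,J_j)$.
Then $E_{ij}\supseteq S_i\cup S_j$, and $|E_{ij}|<k$ if the inclusion is strict. If no inclusion is
strict, the union of the three complements is $S_0\cup S_1\cup S_2$. If exactly one is strict, say
that for $E_{01}$, the union is $E_{01}\cup S_2$. If at least two are strict, the corresponding sets
$E_{ij}$ together contain $S_0\cup S_1\cup S_2$, and hence the whole union. In each case the union has
at most $3k$ elements.
\end{proof}

\begin{proposition}\label{prop:suf}
Let $|X|\geq3r$. Suppose that every $2$-cocycle on $\Delta_X$ whose support does not contain $r$
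pairwise disjoint triangles has a flat $(r-1)$-barrier. Then Theorem \ref{thm:chain} holds for $X$ and
$r$.
\end{proposition}

\begin{proof}
Let $F$ and $K$ be as in Theorem \ref{thm:chain}, and assume that no vertex of $K$ is covered by $r$
pairwise disjoint triangles. For an oriented triangle $\tau$ of $K$, let $w_\tau(\sigma)$ be the
coefficient of $\tau$ in $F(\sigma)$. Because $C_3(K)=0$, the cochain $w_\tau$ is a cocycle on
$\Delta_X$.

For a vertex $y$ of $K$, let $V_y$ be the rational vector space spanned by the cocycles $w_\tau$ with
$y\in\tau$ and the cocycles $\delta e^*$, where $e$ is an edge of $\Delta_X$ that covers $y$ and $e^*$
is the dual $1$-cochain. Every triangle in the support of an element of $V_y$ covers $y$. By
hypothesis, each element of $V_y$ has a flat $(r-1)$-barrier. There are only finitely many barriers,
and a rational vector space is not a finite union of proper subspaces. Hence a single $(r-1)$-barrier
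$J_y$ is flat for all of $V_y$. By Remark \ref{rem:three}, a barrier containing an edge $e$ is not
flat for $\delta e^*$. So no edge of $J_y$ covers $y$, and consequently no vertex of $J_y$ does.

We now define an augmentation preserving chain map $g:C_*(K)\rightarrow C_*(\Delta_X)$. For a vertex
$y$, let $g(y)$ be a vertex of $J_y$. For an edge $\{y,y'\}$, choose $m_{yy'}\in M(J_y,J_{y'})$, and
let $g([y,y'])=-g([y',y])$ be the sum of a path in $J_y$ from $g(y)$ to $m_{yy'}$ and a path in $J_{y'}$
from $m_{yy'}$ to $g(y')$. For a triangle $\tau$, let $g(\tau)$ be any $2$-chain with boundary
$g(\partial\tau)$.

We claim that every diagonal entry of the matrix of $F\circ g$ is zero. The coefficient of a vertex $y$
in $F(g(y))$ is zero because $g(y)$ does not cover $y$. Every edge occurring in $g([y,y'])$ fails to
cover at least one of $y$ and $y'$, so the coefficient of $[y,y']$ in $F(g([y,y']))$ is zero.

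Finally let $\tau=[y_0,y_1,y_2]$. Write $J_i=J_{y_i}$ and $m_i=m_{y_iy_{i+1}}$, with indices modulo
$3$. The cycle $g(\partial\tau)$ is a sum $p_0+p_1+p_2$, where $p_i$ is a walk in $J_i$ from $m_{i-1}$
through $g(y_i)$ to $m_i$. By Corollary \ref{cor:three} with $k=r-1$, some vertex $u$ lies in all three
sets $M(J_i,J_{i+1})$. Choose a path $q_i$ in $J_i\cap J_{i+1}$ from $m_i$ to $u$. Then
\[ g(\partial\tau)=\sum_{i=0}^2(p_i+q_i-q_{i-1}), \]
and the $i$th summand is a cycle in $J_i$. Write $w_\tau=\delta c$. Each $J_i$ is flat for $w_\tau$, so
$w_\tau(g(\tau))=c(g(\partial\tau))=0$. This is the coefficient of $\tau$ in $F(g(\tau))$, and the
claim is proved.

By the Hopf trace formula, the Lefschetz number of $F\circ g$ is $0$. On the other hand, $F\circ g$
preserves the augmentation and factors through the chain complex of a simplex. Its trace is therefore
$1$ on $H_0(K)$ and $0$ on the higher homology groups. This is a contradiction.
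\end{proof}

\section{Pfaffians}\label{sec:pf}
The next two sections verify the hypothesis of Proposition \ref{prop:suf}. Fix a $2$-cocycle
$w=\delta c$ on $\Delta_X$ and a linear order on $X$. A \emph{packing} is a set of pairwise disjoint
triangles in the support of $w$, and $\nu(w)$ is the largest size of a packing. We aim to show that
the vertex sets of the maximum packings satisfy the basis exchange axiom.

\begin{definition}
For $C\subseteq X$ of odd size, let $c[C]$ be the corresponding principal submatrix of $c$, and put
\[ \omega(C)=\Pf\begin{pmatrix}c[C]&\mathbf 1\\-\mathbf 1^{T}&0\end{pmatrix}, \]
where $\mathbf 1$ is a column of ones. We call $C$ \emph{regular} if $\omega(C)\neq0$. The
\emph{weight} of a family of disjoint regular sets $C_i$ is $\sum_i(|C_i|-1)/2$.
\end{definition}

Replacing $c_{xy}$ by $c_{xy}+s_y-s_x$ amounts to adding multiples of the last row and column to the
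other rows and columns. Thus $\omega(C)$ depends only on $w$. Every one-element set is regular, and
$\omega(\{x,y,z\})=w(x,y,z)$ for $x<y<z$. So the regular triangles are those in the support of $w$.

The next lemma is where characteristic zero is essential.

\begin{lemma}\label{lem:euler}
Suppose that $Z\subseteq X$ has a partition into regular sets of weight at least $\ell$, and that
$|Z|\geq3\ell$. Then $Z$ contains a packing of size $\ell$.
\end{lemma}

\begin{proof}
Let $C$ be regular with $|C|=2j+1\geq3$. As a polynomial in the entries of $c$, the Pfaffian
$\omega(C)$ is homogeneous of degree $j$, and its derivative with respect to $c_{ab}$ is
$\pm\omega(C\setminus\{a,b\})$. Euler's identity gives
\begin{equation}\label{eq:euler}
j\,\omega(C)=\sum_{\{a,b\}\subseteq C}\pm\,c_{ab}\,\omega(C\setminus\{a,b\}).
\end{equation}
The left side is nonzero, so some $C\setminus\{a,b\}$ is regular. Replacing $C$ by
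$C\setminus\{a,b\}$, $\{a\}$ and $\{b\}$ lowers the weight of a partition by one. Hence $Z$ has a
partition into regular sets of weight exactly $\ell$. Among all such partitions, choose one for which
the number $t$ of parts with more than one element is largest.

Suppose that some part $C$ has at least five elements. Then $t<\ell$, and the parts with more than one
element contain $2\ell+t<|Z|$ vertices in total. So there is a part $\{y\}$ with one element. The
matrix $c_{ab}=w(y,a,b)$, with zero row and column at $y$, satisfies $\delta c=w$. Using it in
\eqref{eq:euler}, we find $a,b\in C$ such that both $\{y,a,b\}$ and $C\setminus\{a,b\}$ are regular.
Replacing $C$ and $\{y\}$ by these two sets preserves the weight and increases $t$, which is
impossible. Therefore every part has one or three elements, and exactly $\ell$ parts are triangles.
\end{proof}

\begin{proposition}\label{prop:matroid}
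Let $k=\nu(w)$, and suppose that $|X|\geq3k+3$. Then the vertex sets of the packings of size $k$ are
the bases of a matroid on $X$.
\end{proposition}

\begin{proof}
We may assume that $k\geq1$. Let $I=\{1,\dots,k\}$, regarded as disjoint from $X$, and take
independent indeterminates $t_{xi}$ for $x\in X$ and $i\in I$. For each $i\in I$, let $B_i$ be the
skew-symmetric matrix indexed by $X\sqcup I$ with entries
\[ (B_i)_{xy}=c_{xy}\,t_{xi}\,t_{yi},\qquad (B_i)_{xi}=-(B_i)_{ix}=t_{xi}\qquad(x,y\in X), \]
and with all other entries zero. Put $B=B_1+\dots+B_k$.

Let $Z\subseteq X$ with $|Z|+k$ even. Expand the Pfaffian of $B[Z\sqcup I]$ as a sum over perfect
matchings, and group the terms according to the summand $B_i$ that supplies each factor. The index
$i\in I$ can only be matched using $B_i$, so we obtain
\[ \Pf\,B[Z\sqcup I]=\sum_{(C_1,\dots,C_k)}\pm\prod_{i=1}^k\Bigl(\omega(C_i)\prod_{x\in C_i}t_{xi}\Bigr). \]
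The sum is over the ordered partitions of $Z$ into $k$ sets of odd size. Different partitions give
different monomials. Hence, for any $Z\subseteq X$, the matrix $B[Z\sqcup I]$ is nonsingular if and
only if $Z$ can be partitioned into $k$ regular sets.

Such a partition has weight $(|Z|-k)/2$, and it extends by one-element sets to a partition of $X$ of
the same weight. Since $|X|\geq3(k+1)$ and there is no packing of size $k+1$, Lemma \ref{lem:euler}
shows that the weight is at most $k$. That is, $|Z|\leq3k$. If $|Z|=3k$, the same lemma shows that $Z$
is the vertex set of a packing of size $k$. Conversely, a packing of size $k$ is a partition of its
vertex set into $k$ regular sets.

A nonsingular principal submatrix has independent columns. In the other direction, if a set of columns
of a skew-symmetric matrix is a basis of the column space, then the corresponding rows are a basis of
the row space, and so the corresponding principal submatrix is nonsingular. It follows that the columns
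of $B$ indexed by $I$ are independent, that $B$ has rank $4k$, and that the column bases containing $I$
are exactly the sets $Z\sqcup I$ with $Z$ the vertex set of a packing of size $k$. The required matroid
is obtained from the column matroid of $B$ by contracting $I$.
\end{proof}

\section{Flat barriers}\label{sec:flat}
If a $k$-barrier is flat for $w$, then each triangle in the support of $w$ meets $S$ or has two
vertices in one class, so $\nu(w)\leq k$. We now show that this bound is attained as soon as there is
room for one more triangle.

\begin{theorem}\label{thm:minmax}
Let $w$ be a rational $2$-cocycle on $\Delta_X$, and let $k=\nu(w)$. If $|X|\geq3k+3$, then $w$ has a
flat $k$-barrier.
\end{theorem}

\begin{proof}
We use induction on $k$. If $k=0$, then $w=0$, and we take $S=\emptyset$ and classes with one element.

Suppose that some vertex $v$ is used by every packing of size $k$. The largest packing in
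$X\setminus\{v\}$ then has size $k-1$. By induction the restriction of $w$ to $X\setminus\{v\}$ has a
flat $(k-1)$-barrier, and we add $v$ to its set $S$.

We may therefore assume that each vertex is unused by some packing of size $k$. Consider the dual of
the matroid in Proposition \ref{prop:matroid}. Its bases are the sets of unused vertices of maximum
packings. It has no loops, and its rank is $|X|-3k\geq3$. Let $C_1,\dots,C_m$ be its parallel classes,
so that $m\geq3$, and let $J$ be the complete multipartite graph with these parts.

We first show that $w$ vanishes on every triangle $\{x,y,z\}$ of $J$. If the triangle is independent,
then it is disjoint from some maximum packing, and so it cannot belong to the support. Otherwise it
has rank two. Choose $u$ outside its span. The triangles $\{u,x,y\}$, $\{u,x,z\}$ and $\{u,y,z\}$ are
independent, so $w$ vanishes on them, and the cocycle identity gives $w(x,y,z)=0$.

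The clique complex of $J$ is a join of $m\geq3$ nonempty discrete sets, and hence is simply connected.
Thus every $1$-cycle of $J$ bounds a chain of triangles of $J$. It follows that we can write
$w=\delta c$ with $c=0$ on all edges of $J$.

Now fix a packing of size $k$. In each of its triangles mark one edge on which $c$ is nonzero. Each
marked edge lies within a single class. Call a vertex \emph{spare} if it is not on a marked edge. We
claim that no class contains two spare vertices.

Suppose that $y$ and $y'$ are distinct spare vertices in a class $C$. If $y$ is used by the packing,
then it forms a triangle with a marked edge $\{a,b\}$ lying in some class $C^*$, possibly equal to $C$.
There are at least three unused vertices, and they lie in different classes because they form a basis.
Choose an unused vertex $u\notin C\cup C^*$. Then $w(u,a,b)=c_{ab}\neq0$, so replacing $y$ by $u$ gives
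a packing of size $k$ with the same marked edges in which $y$ is unused. Next do the same for $y'$.
The replacement vertex again lies outside $C$, so $y$ remains unused. We have now found a basis that
contains the parallel elements $y$ and $y'$. This contradiction proves the claim.

Each class is thus a disjoint union of marked edges and at most one further vertex. Hence
$\sum_i\lfloor|C_i|/2\rfloor=k$. Move one vertex from each class of even size into a set $S$. The
result is a $k$-barrier whose graph is contained in $J$, and it is therefore flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Let $w$ be a $2$-cocycle with $\nu(w)\leq r-1$. Then $|X|\geq3r\geq3\nu(w)+3$, so Theorem
\ref{thm:minmax} gives a flat $\nu(w)$-barrier, which is also an $(r-1)$-barrier. Now apply Proposition
\ref{prop:suf}.
\end{proof}

By Section \ref{sec:pre}, this completes the proofs of Theorems \ref{thm:main} and \ref{thm:leray}.

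\section{Counterexamples}\label{sec:count}
We finish by showing that the hypotheses above cannot be weakened. The first example is Karasev's
\cite{ka}, and we include the short argument.

\begin{proposition}[Karasev \cite{ka}]\label{prop:sharp}
Let $r\geq2$ and $|X|=3r-1$. There is a continuous map from $\Delta_X$ to a finite contractible complex
of dimension two that has no $r$-fold Tverberg point.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the barycentric subdivision of the $1$-skeleton of $\Delta_X$, and let $Y$ be the cone
over $\Gamma$. Define a simplicial map $f$ on the barycentric subdivision of $\Delta_X$ to be the
identity on $\Gamma$ and to send the barycenter of every face with at least three vertices to the apex.
A point of $\Gamma$ has exactly one preimage. A point of $Y\setminus\Gamma$ lies only in images of
faces with at least three vertices, and no $r$ such faces are pairwise disjoint.
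\end{proof}

In this example every nonempty intersection of the sets $A_\sigma=f(\sigma)$ is a cone or a simplex,
and every union of them is a subcomplex of a contractible complex of dimension two. Their nerve is
therefore $2$-Leray over $\Q$, so Theorem \ref{thm:leray} is sharp as well.

\begin{remark}
Theorem \ref{thm:minmax} fails when $|X|=3k+2$ and $k\geq1$. Take $X\subset\Q$ and
$c_{xy}=xy^2-x^2y$. Then $\delta c$ is a Vandermonde determinant and is nonzero on every triangle, so
$\nu(\delta c)=k$. Every $k$-barrier has at least three classes, and so none is flat.
\end{remark}

\begin{remark}
Theorem \ref{thm:minmax} also fails with coefficients in $\mathbb F_2$. Let
$X=\mathbb Z/5\cup\{\infty\}$, and let $c$ be the indicator function of the five edges $\{i,i+1\}$. The
support of $\delta c$ consists of the ten triangles $\{\infty,i,i+1\}$ and $\{i,i+1,i+3\}$, which form
the six-vertex projective plane. No two of them are disjoint. A flat $1$-barrier would force all ten to
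contain a fixed vertex, or all ten to contain an edge of a fixed triangle. But each vertex lies in only
five of them, and each edge in only two.
\end{remark}

Theorem \ref{thm:main} and Proposition \ref{prop:sharp} together give the exact answer in dimension
two.

\begin{theorem}
Let $r\geq2$ be any integer. Every continuous map from $\Delta_X$ to a metric space of dimension at
most two has an $r$-fold Tverberg point if and only if $|X|\geq3r$.
\end{theorem}

\end{document}
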